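\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\spn}[1]{\|#1\|_{\omega\textrm{-span}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title{Sinkhorn's algorithm with general log-concave marginals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize
\begin{tabular}{l@{} p{350pt}}
\hline \\[-.2em]
\textsc{Abstract}: \ & We study Sinkhorn's algorithm for entropic optimal transport with
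quadratic cost. The two marginals are only assumed to be log-concave, so both may be
non-smooth and have exponential tails. We prove exponential convergence for every
regularization parameter $\varepsilon>0$, at a rate of the optimal order $\varepsilon$. The
main step is a contraction estimate in a weighted span norm, whose weight comes from the
Hessian metric of the optimal potential. It gives a spectral gap for every Schr\"odinger bridge
between log-concave densities. An example shows that heavier tails can destroy the gap.\\[0.5em]
\textsc{Keywords:} \ & Sinkhorn's algorithm, Schr\"odinger bridge, weighted span norms,
log-concave measures\\
\textsc{MSC2020:} \ & 49Q22, 60J05, 60E15\\[1em]
\hline
\end{tabular}
}

\section{Introduction}
Entropic regularization is a standard way to compute optimal transport \cite{Cut}. For
probability measures $\mu,\nu$ on $\bR^d$, the cost $c(x,y)=|x-y|^2/2$ and a parameter
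$\varepsilon>0$, one looks for the coupling $\pi$ of $\mu$ and $\nu$ which minimizes
\begin{equation}\label{eq:EOT}
\int c\,d\pi+\varepsilon H[\pi\,\|\,\mu\otimes\nu],
\end{equation}
where $H$ is relative entropy. The minimizer is called the Schr\"odinger bridge. Sinkhorn's
algorithm approximates it by measures $\pi_n$, obtained by fitting the two marginals in turn.

For bounded costs, exponential convergence follows from contraction of Hilbert's projective
metric \cite{FraLor,CheGeoPav}. For compactly supported marginals, one of them log-concave,
Chizat, Delalande and Va\v{s}kevi\v{c}ius \cite{CDV} obtained a contraction factor
$1-\Theta(\varepsilon)$, and showed that this order cannot be improved.

The unbounded case is harder. Conforti, Durmus and Greco \cite{CDG} treated potentials which are
strongly convex at infinity, for large $\varepsilon$. Eckstein \cite{Eck} allowed every
$\varepsilon$, but for the quadratic cost required tails lighter than Gaussian. Akyildiz,
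Del Moral and Miguez \cite{ADM} used drift and minorization conditions, under which the
potentials of the marginals must dominate the integrated cost. The result closest to ours is due
to Chiarini, Conforti, Greco and Tamanini \cite{CCGT}. They proved exponential convergence for all
$\varepsilon$ from a semiconcavity bound along the iterates and a transport inequality. This
covers strongly log-concave marginals, and some pairs in which one of the two marginals is not
sub-Gaussian. See \cite{DelJas} for a recent survey.

To our knowledge, the case of general log-concave marginals has remained open, even for two
Laplace laws on the line. For such a pair the cost has no exponential moment. Thus the
convergence theorem of \cite{NutWie} and the $O(1/n)$ bound for the couplings in \cite{GhoNut} do
not apply either. What is available includes the $O(1/n)$ bound for the marginals \cite{Leg} and
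convergence in Wasserstein distance \cite{EckNut}.

We settle this case. Let $\sigma_\mu^2,\sigma_\nu^2$ be the traces of the covariance matrices of
$\mu,\nu$. For any two log-concave densities and any $\varepsilon>0$ we prove that
\begin{equation}\label{eq:intro}
H[\pi\,\|\,\pi_n]\le\exp\Big(-\frac{c_0\,\varepsilon\,(n-n_0)}{\varepsilon+\sigma_\mu\sigma_\nu}\Big),
\qquad n\ge n_0,
\end{equation}
where $c_0>0$ is universal, and $n_0=O(\varepsilon^{-1}\ln^2\varepsilon^{-1})$ as
$\varepsilon\to0$ for the usual initialization. We also show that the maximal correlation of
$\pi$ is less than one and governs the asymptotic rate. The order of the rate in $\varepsilon$ is
optimal. Its dependence on the dimension is not optimal for isotropic Gaussians, and we do not
try to optimize $c_0$.

The method is taken from risk sensitive control. A Sinkhorn step is the logarithm of an
expectation of an exponential, as is the Bellman operator studied by Pitera and Stettner
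\cite{PitSte}. They compare values of that operator through Esscher transformed kernels. Following
Hairer and Mattingly \cite{HaiMat}, they then combine a drift inequality for these kernels with a
local mixing bound, and obtain a contraction in a weighted span norm. We use this scheme for the
Esscher kernels of the optimal potentials. In \cite{PitSte} the weight is part of the assumptions,
whereas here it has to be found. We take the exponential of a small multiple of the distance in
the Hessian metric of the unknown potential, so that no bound on this Hessian is needed.

Several other ideas are borrowed. The Cram\'er--Rao and Brascamp--Lieb inequalities were paired
in entropic transport by Chewi and Pooladian \cite{ChePoo}. Kolesnikov \cite{Kol} showed that the
Hessian metric of unregularized transport between log-concave measures has non-negative
Bakry--\'Emery curvature, and Proposition~\ref{pr:var} below is a discrete counterpart of this
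fact. The principle that non-negative curvature turns a first moment bound into a spectral gap is
due to E.~Milman \cite{Mil}. The Pr\'ekopa--Leindler inequality was applied to the dual functional
in \cite{CDV}. We apply Pr\'ekopa's theorem pointwise to the iteration itself.

Section~\ref{S:prelim} contains the assumptions and the definition of the algorithm. The weight
is constructed in Section~\ref{S:norms}. In Section~\ref{S:contraction} we prove the span
contraction and the spectral gap, and in Section~\ref{S:conv} we deduce \eqref{eq:intro}.
Section~\ref{S:examples} gives examples and discusses sharpness.

\section{Preliminaries}\label{S:prelim}
Starting from a measurable function $f_0$ of the variable $y$, Sinkhorn's algorithm sets
\begin{align*}
f_{n+1}(x)&=\varepsilon\ln\int e^{-(c(x,y)+f_n(y))/\varepsilon}\,\nu(dy)\qquad(n\text{ even}),\\
f_{n+1}(y)&=\varepsilon\ln\int e^{-(c(x,y)+f_n(x))/\varepsilon}\,\mu(dx)\qquad(n\text{ odd}),
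\end{align*}
and $\pi_n:=e^{-(c+f_n+f_{n+1})/\varepsilon}\,\mu\otimes\nu$. We work under two assumptions.
\begin{enumerate}
\item[(A.1)] $\mu=e^{-U}dx$ and $\nu=e^{-V}dy$ are probability measures, and
$U,V\colon\bR^d\to(-\infty,\infty]$ are convex.
\item[(A.2)] $f_0\in L^2(\nu)$ and $f_1\in L^2(\mu)$.
\end{enumerate}
Assumption (A.1) allows any convex supports and requires no smoothness. It implies that all
moments of $\mu$ and $\nu$ are finite. Assumption (A.2) holds for the usual choice $f_0=0$, as we
check below. We write $C$ for universal constants, and put
\[
\bar c:=\int c\,d(\mu\otimes\nu),\qquad
\tau:=1+\frac{\sigma_\mu\sigma_\nu}{\varepsilon},\qquad
\kappa:=1+\frac{\bar c}{\varepsilon}\ \ge\tau .
\]

Since $\bar c<\infty$, problem \eqref{eq:EOT} has a unique minimizer, and it has the form
\[
\pi=e^{-(c+f^\mu+f^\nu)/\varepsilon}\,\mu\otimes\nu,
\]
with $f^\mu\in L^1(\mu)$ and $f^\nu\in L^1(\nu)$ unique up to opposite additive constants; see
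\cite[Theorem 4.2]{Nut}. These functions form a fixed point of the iteration. We choose the
versions for which the fixed point equations hold everywhere, and normalize them by
$\nu(f^\nu)=0$. The errors are
\[
h_n:=(f_n-f^\nu)/\varepsilon\quad(n\text{ even}),\qquad
h_n:=(f_n-f^\mu)/\varepsilon\quad(n\text{ odd}).
\]
For a function $h$ of one variable, the mean $\bar h$ and the norm $\|h\|_2$ refer to the
corresponding marginal of $\pi$.

\begin{proposition}\label{pr:L2}
Under {\rm(A.1)} we have $\|f^\mu\|_2+\|f^\nu\|_2\le C\varepsilon\kappa$. If $f_0=0$, then
{\rm(A.2)} holds and $\|h_0\|_2+\|h_1\|_2\le C\kappa$.
\end{proposition}
\begin{proof}
Let $c_\mu(y):=\int c(x,y)\mu(dx)$ and $c_\nu(x):=\int c(x,y)\nu(dy)$. Under the log-concave
measure $\mu\otimes\nu$, the fourth and second moments of the seminorm $|x-y|$ are comparable
\cite{Bor}. Hence $\|c_\mu\|_2+\|c_\nu\|_2\le C\bar c$.

The value of \eqref{eq:EOT} is $-\mu(f^\mu)$, so $\mu(f^\mu)\le0$. Jensen's inequality in the
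fixed point equations gives $f^\mu\ge-c_\nu$ and $f^\nu\ge-c_\mu$. The function
$Z:=(c+f^\mu+f^\nu)/\varepsilon$ satisfies $\pi(e^Z)=1$, and so $\pi(Z_+^2)\le2$. As $c\ge0$, both
$|f^\mu(x)|$ and $|f^\nu(y)|$ are at most $\varepsilon Z_+(x,y)+c_\mu(y)+c_\nu(x)$. This proves the
first claim. The second follows because $-c_\nu\le f_1\le0$ when $f_0=0$.
\end{proof}

We now centre each marginal and divide both variables by $\sqrt\varepsilon$, keeping the
notation $\mu,\nu,U,V,\pi$. In these coordinates
\begin{equation}\label{eq:pi}
\pi=e^{\ip xy-\phi(x)-\psi(y)}\,\mu\otimes\nu,\qquad \int\ip xy\,d\pi\le\tau,
\end{equation}
where
\[
\phi(x)=\ln\int e^{\ip xy-\psi(y)}\nu(dy),\qquad \psi(y)=\ln\int e^{\ip xy-\phi(x)}\mu(dx).
\]
Let $\sX$ and $\sY$ be the interiors of $\{U<\infty\}$ and $\{V<\infty\}$, regarded as disjoint
spaces. They have full measure and contain the barycentres, which are now $0$. On $\sX\sqcup\sY$
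consider the Markov kernel
\begin{equation}\label{eq:Q}
Q(x,dy):=e^{\ip xy-\phi(x)-\psi(y)}\nu(dy),\qquad
Q(y,dx):=e^{\ip xy-\phi(x)-\psi(y)}\mu(dx).
\end{equation}
It consists of the conditional laws of $\pi$. The measure $Q(x,\cdot)$ is the Esscher transform of
$e^{-\psi}\nu$ with parameter $x$, and likewise for $Q(y,\cdot)$. The algorithm becomes
\begin{equation}\label{eq:T}
h_{n+1}=Th_n,\qquad Th:=\ln Q(e^{-h}),\qquad \pi_n=e^{-h_n-h_{n+1}}\pi .
\end{equation}

The functions $\phi$ and $\psi$ are convex and almost everywhere finite on $\sX$ and $\sY$, so they
are finite there. Being logarithmic Laplace transforms, they are smooth on these open sets. The
gradient $\nabla\phi(x)$ is the mean of $Q(x,\cdot)$, and $\nabla^2\phi(x)$ is its covariance
matrix, which is positive definite. The same holds for $\psi$.

If $B\subset\sX$ is a closed ball centred at $x$, then Jensen's inequality on $B$ gives
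$\psi(y)\ge\ip xy+\ln|B|-\sup_B(\phi+U)$. Together with the symmetric bound, this shows that
\begin{equation}\label{eq:bdd}
\text{the densities in \eqref{eq:Q} are bounded, locally uniformly in the starting point.}
\end{equation}
In particular, $Qh$ is finite everywhere if $h$ is integrable.

Finally, let $\rho$ be the maximal correlation of $\pi$. This is the least constant such that
\begin{equation}\label{eq:rho}
\|Qh-\bar h\|_2\le\rho\,\|h-\bar h\|_2
\end{equation}
for all $h\in L^2(\mu)$. By taking adjoints, the same constant is obtained for $h\in L^2(\nu)$.

\section{Weighted norms}\label{S:norms}
For a locally Lipschitz function $f$ we define, almost everywhere,
\[
\Gamma(f):=\ip{(\nabla^2\phi)^{-1}\nabla f}{\nabla f}\ \text{ on }\sX,\qquad
\Gamma(f):=\ip{(\nabla^2\psi)^{-1}\nabla f}{\nabla f}\ \text{ on }\sY .
\]
We use the Brascamp--Lieb inequality \cite{BraLie} in the following form. Let $\Lambda$ be a
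probability measure with density proportional to $e^{-\psi-G}$ on $\sY$, where
$G\colon\sY\to\bR$ is convex. Then
\begin{equation}\label{eq:BL}
\Var_\Lambda(f)\le\int\Gamma(f)\,d\Lambda
\end{equation}
for every bounded locally Lipschitz $f$. The same holds on $\sX$, with $\phi$ in place of $\psi$.
Smoothness of $G$ is not needed: on a compact convex subset of $\sY$ it is a uniform limit of
smooth convex functions, and such subsets exhaust $\sY$.

\begin{proposition}\label{pr:var}
Assume {\rm(A.1)}. Let $f$ be a bounded measurable function on $\sX$ or $\sY$, and let $n\ge1$.
Then $Q^nf$ is smooth and
\begin{equation}\label{eq:rev}
n\,\Gamma(Q^nf)\le Q^n(f^2)-(Q^nf)^2 .
\end{equation}
If $f$ is also locally Lipschitz, then
\begin{equation}\label{eq:poi}
Q^n(f^2)-(Q^nf)^2\le n\,Q^n\Gamma(f)\qquad\text{and}\qquad \Gamma(Q^nf)\le Q^n\Gamma(f).
\end{equation}
\end{proposition}
\begin{proof}
Write $\Var_Q(f):=Q(f^2)-(Qf)^2$, and suppose that $f$ is defined on $\sY$; the other case is
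symmetric. Differentiation under the integral sign shows that $Qf$ is smooth, and that
$\ip{\nabla Qf(x)}{z}$ is the covariance of $f(y)$ and $\ip zy$ under $Q(x,dy)$. By the Schwarz
inequality its square is at most $\Var_Q(f)(x)\,\ip{\nabla^2\phi(x)z}{z}$ for every $z\in\bR^d$.
Hence $\Gamma(Qf)\le\Var_Q(f)$.

For locally Lipschitz $f$, inequality \eqref{eq:BL} with $G(y)=V(y)-\ip xy$ gives
$\Var_Q(f)\le Q\Gamma(f)$. Thus $\Gamma(Qf)\le Q\Gamma(f)$, and iteration gives the second part of
\eqref{eq:poi}.

As in the semigroup proof of local Poincar\'e inequalities \cite{BGL}, we now write
\[
Q^n(f^2)-(Q^nf)^2=\sum_{j=0}^{n-1}Q^{n-1-j}\Var_Q(Q^jf).
\]
The $j$-th term is at least $Q^{n-1-j}\Gamma(Q^{j+1}f)\ge\Gamma(Q^nf)$, because $Q^{j+1}f$ is smooth.
If $f$ is locally Lipschitz, it is also at most $Q^{n-j}\Gamma(Q^jf)\le Q^n\Gamma(f)$.
\end{proof}

We measure lengths of piecewise $C^1$ curves in $\sX$ in the Riemannian metric $\nabla^2\phi$. Let
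$D(x)$ be the infimum of the lengths of curves from $0$ to $x$. The metric need not be complete,
and we will not use geodesics. The function $D$ is locally Lipschitz, and $\Gamma(D)\le1$ almost
everywhere. If a smooth function $g$ satisfies $\Gamma(g)\le L^2$ along a curve of length $l$, then
it changes by at most $Ll$ along that curve.

Put $s:=\sqrt\tau\ge1$, and let $t$ be the least even integer with $t\ge5\cdot10^5s^2$. Set
\begin{equation}\label{eq:const}
\theta:=\frac st,\qquad a:=\theta s=t\theta^2\in[10^{-6},\,2\cdot10^{-6}],\qquad
W:=e^{\theta D},\qquad \omega:=W-1 .
\end{equation}
As in \cite{HaiMat,PitSte}, the weight $\omega$ defines, for measurable $f\colon\sX\to\bR$,
\[
\|f\|_\omega:=\sup_{x}\frac{|f(x)|}{1+\omega(x)},\qquad
\spn f:=\sup_{x,x'}\frac{f(x)-f(x')}{2+\omega(x)+\omega(x')}.
\]

\begin{proposition}\label{pr:weight}
Assume {\rm(A.1)}. Then
\begin{enumerate}
\item[1)] $\mu(D)\le s$.
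\item[2)] If $\|f\|_\omega<\infty$, there is $b\in\bR$ such that $|f-b|\le\spn f\,W$.
\end{enumerate}
\end{proposition}
\begin{proof}
1) Applying the Schwarz inequality on the segment from $0$ to $x$, we get
\[
D(x)^2\le\int_0^1\ip{\nabla^2\phi(zx)x}{x}\,dz=\ip{x}{\nabla\phi(x)-\nabla\phi(0)} .
\]
The measure $\mu$ is centred and $\nabla\phi(x)$ is the mean of $Q(x,\cdot)$. Therefore
$\mu(D^2)\le\int\ip xy\,d\pi\le s^2$, by \eqref{eq:pi}.

2) This is \cite[Lemma 2.1]{HaiMat}. With $L=\spn f$ we have $f(x)-LW(x)\le f(x')+LW(x')$ for all
$x,x'$, so $b=\inf(f+LW)$ works.
\end{proof}

\section{Span contraction}\label{S:contraction}
Since $t$ is even, $P:=Q^t$ is a Markov kernel on $\sX$ which preserves $\mu$. By \eqref{eq:T}, it is
the formal linearization of $t$ Sinkhorn steps at the fixed point. The following estimate is the
core of the paper.

\begin{theorem}\label{th:contraction}
Under {\rm(A.1)}, every measurable $f\colon\sX\to\bR$ with $\|f\|_\omega<\infty$ satisfies
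\[
\spn{Pf}\le(1-a)\,\spn f .
\]
\end{theorem}

We prepare the proof with three lemmas. The first gives a drift for $D$, the second transfers it
to $W$, and the third gives mixing on a ball. Throughout, $D_N:=\min(D,N)$.

\begin{lemma}\label{lem:drift}
For every $x\in\sX$,
\[
PD(x)\le D(x)+2s-\tfrac12\min\{D(x),20s\}.
\]
\end{lemma}
\begin{proof}
Let $g:=PD_N$. By \eqref{eq:poi} we have $\Gamma(g)\le1$, so $g(x)\le g(x')+D(x)+D(x')$. Integrating
in $x'$, and using $\mu(g)\le\mu(D)\le s$, we obtain
\begin{equation}\label{eq:crude}
g\le D+2s .
\end{equation}

Next we improve the gradient bound on the ball $\{D\le20s\}$. Let $M:=352s$, so that $t\ge4M^2$.
Write $g=g_1+g_2$, where $g_1:=P\min(D_N,M)$ and $g_2:=P(D_N-M)_+$. By \eqref{eq:rev},
\[
\Gamma(g_1)\le\frac{M^2}{4t}\le\frac1{16}.
\]
We have $\Gamma((D_N-M)_+)\le\mathbf 1_{\{D_N>M\}}$ almost everywhere. On the ball, \eqref{eq:poi},
Markov's inequality and \eqref{eq:crude} therefore give
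\[
\Gamma(g_2)\le P\mathbf 1_{\{D_N>M\}}\le\frac gM\le\frac{22s}{M}=\frac1{16}.
\]
Hence $\sqrt{\Gamma(g)}\le1/2$ on the ball.

Take a curve of length $l$ from $0$ to $x$. Its initial part of length $\min\{l,20s\}$ lies in the
ball, and on the rest of the curve $\Gamma(g)\le1$. Thus
\[
g(x)\le g(0)+l-\tfrac12\min\{l,20s\}.
\]
By \eqref{eq:crude}, $g(0)\le2s$. It remains to let $l$ tend to $D(x)$, and then $N\to\infty$.
\end{proof}

\begin{lemma}\label{lem:exp}
We have $PW\le e^{3a}W$ on $\sX$. Moreover,
\[
PW\le e^{-7a}W\ \text{ on }\{D\ge20s\},\qquad P(W^2)\le2\ \text{ on }\{D\le20s\}.
\]
\end{lemma}
\begin{proof}
We use the usual derivation of exponential moments from a Poincar\'e inequality \cite{AidStr}.
Fix $x$ and put $F(z):=P(e^{zD_N})(x)$. Let $z>0$ satisfy $tz^2\le2$. Applying \eqref{eq:poi} to
$e^{zD_N/2}$ gives $F(z)-F(z/2)^2\le\frac14tz^2F(z)$. Since $-\ln(1-r)\le2r$ for
$0\le r\le1/2$, this yields
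\[
\ln F(z)\le2\ln F(z/2)+\tfrac12tz^2 .
\]
We iterate, note that $2^k\ln F(2^{-k}z)\to zPD_N(x)$, and let $N\to\infty$. The result is
\[
P(e^{zD})\le\exp\big(zPD+tz^2\big).
\]
By Lemma~\ref{lem:drift}, $PD\le D+2s$ everywhere and $PD\le D-8s$ on $\{D\ge20s\}$. The choice
$z=\theta$ and \eqref{eq:const} give the first two claims. On $\{D\le20s\}$ the choice $z=2\theta$
gives $P(W^2)\le e^{48a}\le2$.
\end{proof}

For $x,x'\in\sX$ let $\bH_{x,x'}:=P(x,\cdot)-P(x',\cdot)$, and let $|\bH_{x,x'}|$ be its total
variation measure.

\begin{lemma}\label{lem:mix}
If $D(x)\le20s$ and $D(x')\le20s$, then $\int W\,d|\bH_{x,x'}|\le1/2$.
\end{lemma}
\begin{proof}
For measurable $f$ with values in $[0,1]$, inequality \eqref{eq:rev} gives $\Gamma(Pf)\le1/(4t)$.
Joining $x$ to $x'$ through $0$, we get
\[
|Pf(x)-Pf(x')|\le\frac{40s}{2\sqrt t}=20\sqrt a\le\frac1{32}.
\]
Hence $|\bH_{x,x'}|(\sX)\le1/16$. By the Schwarz inequality and Lemma~\ref{lem:exp},
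\[
\Big(\int W\,d|\bH_{x,x'}|\Big)^2\le\frac1{16}\big(P(W^2)(x)+P(W^2)(x')\big)\le\frac14 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:contraction}]
The measure $\bH_{x,x'}$ has total mass zero. With $b$ from Proposition~\ref{pr:weight},
\[
Pf(x)-Pf(x')=\int(f-b)\,d\bH_{x,x'}\le\spn f\int W\,d|\bH_{x,x'}| .
\]
It is therefore enough to prove that
\begin{equation}\label{eq:goal}
\int W\,d|\bH_{x,x'}|\le(1-a)\big(W(x)+W(x')\big).
\end{equation}
By symmetry we may assume that $D(x)\ge D(x')$.

\emph{Case a)} $D(x)\le20s$. Then \eqref{eq:goal} follows from Lemma~\ref{lem:mix}, since $W\ge1$.

\emph{Case b)} $D(x)>20s$. By Lemma~\ref{lem:exp} and the inequality $W(x)\ge W(x')$,
\[
\int W\,d|\bH_{x,x'}|\le e^{-7a}W(x)+e^{3a}W(x')
\le\frac{e^{-7a}+e^{3a}}2\big(W(x)+W(x')\big).
\]
The last factor in front of the bracket is at most $1-2a+17a^2\le1-a$.
\end{proof}

\begin{corollary}\label{cor:gap}
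Under {\rm(A.1)}, the maximal correlation of the Schr\"odinger bridge satisfies
\[
\rho\le e^{-c_0/\tau}=\exp\Big(-\frac{c_0\,\varepsilon}{\varepsilon+\sigma_\mu\sigma_\nu}\Big),
\qquad c_0:=10^{-12}.
\]
\end{corollary}
\begin{proof}
This is the standard passage from geometric ergodicity to a spectral gap for reversible chains
\cite{RobRos}. Lemma~\ref{lem:exp} gives $PW\le e^{-7a}W+2$. Hence $P^kW\le e^{-7ak}W+K$, where
$K:=2/(1-e^{-7a})$. By invariance and Jensen's inequality,
\[
\mu(\min(W,N))\le\mu\big(\min(e^{-7ak}W+K,N)\big).
\]
Letting $k\to\infty$ and then $N\to\infty$, we get $\mu(W)\le K$.

Let $f$ be bounded, with $\mu(f)=0$ and $\|f\|_2=1$. Theorem~\ref{th:contraction} gives
\[
|P^kf|\le(1-a)^k\spn f\,(W+K).
\]
The operator $Q^2$ is self-adjoint and non-negative on $L^2(\mu)$. By Jensen's inequality for the
spectral measure of $f$,
\[
\|Qf\|_2^{kt}=\mu(fQ^2f)^{kt/2}\le\mu(fP^kf)\le2K\|f\|_\infty\spn f\,(1-a)^k .
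\]
Letting $k\to\infty$ gives $\|Qf\|_2\le e^{-a/t}$. Bounded functions are dense in $L^2(\mu)$, and
$a/t=a^2/s^2\ge c_0/\tau$.
\end{proof}

\section{Convergence of the algorithm}\label{S:conv}
We now return to the nonlinear iteration \eqref{eq:T}. We measure the errors by
\[
\delta_n:=H[\pi\,\|\,\pi_n],\qquad v_n:=\|h_n-\bar h_n\|_2,\qquad u_n:=v_n+v_{n+1}.
\]

\begin{theorem}\label{th:main}
Assume {\rm(A.1)} and {\rm(A.2)}, and let $\varepsilon>0$ be arbitrary.
\begin{enumerate}
\item[1)] For every $q\in(\rho,1)$ we have $\delta_n=O(q^{2n})$ and $u_n=O(q^n)$. Moreover, there is
$\gamma\in\bR$ such that $h_n-(-1)^n\gamma=O(q^n)$, uniformly on compact subsets of $\sX$ and $\sY$.
\item[2)] There is a universal constant $C$ such that, with
$n_0:=C\big(\delta_0+\tau\ln^2(2+\delta_0+u_0)\big)$,
\[
H[\pi\,\|\,\pi_n]\le e^{-c_0(n-n_0)/\tau},\qquad n\ge n_0 .
\]
If $f_0=0$, one may take $n_0=C\kappa\ln^2(1+\kappa)$.
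\end{enumerate}
\end{theorem}

The errors $h_n$ need not be bounded, or even exponentially integrable, so $T$ cannot be treated
as a small perturbation of $-Q$. Instead we use the fact that $T^2$ is concave, like the Bellman
operator of a minimization problem.

\begin{lemma}\label{lem:concave}
Let $h$ be an integrable function on $\sX$ or $\sY$. Then $Th\ge-Qh$. If $Th<\infty$ almost
everywhere, then $T^2h\le Q^2h$.
\end{lemma}
\begin{proof}
The first claim is Jensen's inequality. For the second, let $h$ be defined on $\sY$, fix
$y\in\sY$, and assume first that $h\le N$. By H\"older's inequality, the function
\[
\Lambda(z,x):=\phi(x)+T(zh)(x)=\ln\int e^{\ip x{y'}-\psi(y')-zh(y')}\,\nu(dy')
\]
is jointly convex on $[0,1]\times\sX$. Pr\'ekopa's theorem \cite{Pre} states that integrating a
log-concave function over some of its variables gives a log-concave function. It shows that
\[
z\longmapsto T^2(zh)(y)=-\psi(y)+\ln\int_{\sX}e^{\ip xy-\Lambda(z,x)-U(x)}\,dx
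\]
is concave. This function vanishes at $0$ and is at most $zN$. Using the first claim, we get for
$0<z\le1$
\[
T^2h\le\frac{T^2(zh)}z\le\frac{\ln Q(e^{zQh})}z\le Q\Big(\frac{e^{zQh}-1}z\Big).
\]
Since $Qh\le N$, the right-hand side decreases to $Q^2h$ as $z\downarrow0$.

For general $h$, apply this to $\min(h,N)$ and let $N\to\infty$. Then $T\min(h,N)$ decreases to
$Th$ almost everywhere, so $T^2\min(h,N)$ increases to $T^2h$. The case of a function on $\sX$ is
symmetric.
\end{proof}

We have $h_0,h_1\in L^2$ by (A.2) and Proposition~\ref{pr:L2}. By induction,
Lemma~\ref{lem:concave} shows that every $h_n$ is in $L^2$, and that
\begin{equation}\label{eq:sandwich}
\begin{aligned}
-Q^{2k-1}h_{j+1}&\le h_{j+2k}\le Q^{2k}h_j &&(k\ge1),\\
-Q^{2k+1}h_j&\le h_{j+2k+1}\le Q^{2k}h_{j+1} &&(k\ge0).
\end{aligned}
\end{equation}
This is where log-concavity of both marginals is used: the upper bound on one side gives the
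lower bound on the other.

By \eqref{eq:T}, $\delta_n=\bar h_n+\bar h_{n+1}$. The measures $\pi_n$ and $\pi$ have the same
marginal in the variable of $h_{n+1}$. In the variable of $h_n$, the marginal of $\pi_n$ has density
$e^{h_{n+2}-h_n}$ with respect to that of $\pi$. The relative entropy of the true marginal with
respect to this one is
\begin{equation}\label{eq:pyth}
\Delta_n:=\bar h_n-\bar h_{n+2}=\delta_n-\delta_{n+1}\ge0 .
\end{equation}
Both the total variation distance and the $L^2$ distance between the square roots of the
densities of these two marginals are at most $\sqrt{\Delta_n}$.

For $n>j$, let $I_{j,n}:=[-\bar h_{j+1},\bar h_j]$ if $n-j$ is even, and
$I_{j,n}:=[-\bar h_j,\bar h_{j+1}]$ if $n-j$ is odd. This interval has length $\delta_j$, and
$I_{j,n+1}=-I_{j,n}$. From \eqref{eq:sandwich} and \eqref{eq:rho} we obtain
\begin{equation}\label{eq:interval}
\|\dist(h_n,I_{j,n})\|_2\le\rho^{\,n-j-1}u_j,\qquad\text{and hence}\qquad
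u_n\le\delta_j+2\rho^{\,n-j-1}u_j .
\end{equation}
In particular, $u_n\le\delta_0+2u_0$ for all $n$.

It remains to control $\delta_n$. Put $w:=h_n+h_{n+1}$, a function on $\sX\times\sY$, and
$\ell(z):=e^{-z}-1+z$. Since $\pi(e^{-w})=1$, we have
\begin{equation}\label{eq:ell}
\delta_n=\int\ell(w)\,d\pi .
\end{equation}
The next lemma shows that the errors become small. It is a truncated form of the argument used
for sublinear rates in \cite{DGK,GhoNut}.

\begin{lemma}\label{lem:entrance}
Let $\alpha\in(0,1]$, and let $k\ge1$ be an integer with $\rho^{k-1}(\delta_0+2u_0)\le\alpha/10$.
Then $\delta_n\le\alpha$ and $u_n\le2\alpha$ for all
\[
n\ge k+(k+1)\lceil\log_2(2+\delta_0/\alpha)\rceil+1296\,\delta_0/\alpha^2 .
\]
\end{lemma}
\begin{proof}
Let $n>j$, $r:=\rho^{\,n-j-1}u_j$ and $M:=\delta_j+2$. We first show that
\begin{equation}\label{eq:slow}
\delta_n\le M\big(3\sqrt{\Delta_n}+7r^2\big).
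\end{equation}
Let $G$ be the set on which $\dist(h_n,I_{j,n})\le1$ and $\dist(h_{n+1},I_{j,n+1})\le1$. By
\eqref{eq:interval} and Chebyshev's inequality,
\[
\pi(G^c)\le2r^2,\qquad \pi_n(G^c)\le2r^2+\sqrt{\Delta_n}.
\]
Truncate $h_n$ and $h_{n+1}$ to the closed $1$-neighbourhoods of their intervals, and let $\tilde w$
be the sum of the truncations. Then $\tilde w=w$ on $G$ and $|\tilde w|\le M$. Each truncation
depends on one variable and has oscillation at most $M$, so
$\int\tilde w\,d(\pi-\pi_n)\le M\sqrt{\Delta_n}$. Since $\ell(z)\le z(1-e^{-z})$ for all $z$,
\[
\int_G\ell(w)\,d\pi\le\int_G\tilde w\,d(\pi-\pi_n)\le M\sqrt{\Delta_n}+M\big(4r^2+\sqrt{\Delta_n}\big).
\]
On $G^c$ we use $\ell(z)\le e^{-z}+z_+$ and
$w_+\le\delta_j+\dist(h_n,I_{j,n})+\dist(h_{n+1},I_{j,n+1})$. The Schwarz inequality gives
\[
\int_{G^c}\ell(w)\,d\pi\le2r^2+\sqrt{\Delta_n}+(2\delta_j+3)r^2 .
\]
Adding the two bounds proves \eqref{eq:slow}.

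Now suppose that $\delta_j>\alpha$, $n\ge j+k$ and $\delta_n>\delta_j/2$. Then $7r^2\le\alpha/12$ and
$\delta_n/M\ge\alpha/6$, so \eqref{eq:slow} gives $\Delta_n\ge\alpha^2/1296$. By \eqref{eq:pyth}, the
sequence therefore falls from $\delta_j$ to at most $\delta_j/2$ within $k+1+648\,\delta_j/\alpha^2$
steps. Summing over successive halvings, it reaches a value at most $\alpha$ within
$(k+1)\lceil\log_2(2+\delta_0/\alpha)\rceil+1296\,\delta_0/\alpha^2$ steps. After $k$ more steps,
\eqref{eq:interval} gives $u_n\le2\alpha$.
\end{proof}

Once the errors are small, $\delta_n$ behaves like the square of $u_n$.

\begin{lemma}\label{lem:quad}
For all $n\ge0$ and $\eta\in(0,1]$,
\[
\delta_{n+1}\le\eta\,\delta_n+\delta_n^2+9u_n^2/\eta .
\]
\end{lemma}
\begin{proof}
We have $\ell(z)\le z^2$ for $z\ge-1$, and $\ell(z)\le e^{-z}$ for $z<-1$. Also
$\pi(w^2)\le\delta_n^2+u_n^2$. By \eqref{eq:ell},
\[
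\delta_n\le\delta_n^2+u_n^2+\pi_n(w<-1).
\]
Since $\bar h_n+\bar h_{n+1}\ge0$, the event $\{w<-1\}$ is contained in $A\cup A'$, where
$A:=\{h_n<\bar h_n-\frac12\}$ and $A':=\{h_{n+1}<\bar h_{n+1}-\frac12\}$. Here
$\pi_n(A')=\pi(A')\le4v_{n+1}^2$, and
\[
\pi_n(A)\le\big(\sqrt{\pi(A)}+\sqrt{\Delta_n}\big)^2\le(1+\eta)\Delta_n+8v_n^2/\eta .
\]
Substituting $\Delta_n=\delta_n-\delta_{n+1}$ and rearranging, we find that $(1+\eta)\delta_{n+1}$ is
at most the right-hand side of the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Fix $q\in(\rho,1)$. Choose an integer $m\ge1$ with $4\rho^{m-1}\le q^m$, and put
$\alpha:=q^{2m+4}/288$. Lemma~\ref{lem:entrance} gives an integer $J$ such that $\delta_n\le\alpha$ and
$u_n\le2\alpha$ for $n\ge J$. For such $n$, Lemma~\ref{lem:quad} with $\eta=q^2/4$ and
\eqref{eq:interval} give
\begin{equation}\label{eq:system}
\delta_{n+1}\le\tfrac12q^2\delta_n+36q^{-2}u_n^2,\qquad u_{n+m}\le\delta_n+\tfrac12q^mu_n .
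\end{equation}
We prove by induction that
\begin{equation}\label{eq:ind}
\delta_{J+i}\le\alpha q^{2i},\qquad u_{J+i}\le2\alpha q^{i-m},\qquad i\ge0 .
\end{equation}
The first bound holds for $i=0$, and the second for $i\le m$. If both hold at $i$, then
\[
\delta_{J+i+1}\le\alpha q^{2i+2}\big(\tfrac12+144\,\alpha q^{-2m-4}\big)=\alpha q^{2i+2}.
\]
If $i>m$ and both hold at $i-m$, then $u_{J+i}\le\alpha q^{2(i-m)}+\alpha q^{i-m}\le2\alpha q^{i-m}$.
This proves \eqref{eq:ind}.

1) The bounds on $\delta_n$ and $u_n$ follow from \eqref{eq:ind}. By \eqref{eq:pyth}, the sequence
$\bar h_{2k}$ decreases and the sequence $-\bar h_{2k+1}$ increases. Their difference tends to zero,
so they have a common limit $\gamma$, and $|\bar h_n-(-1)^n\gamma|\le\delta_n$. We also have
$-Qh_{n+1}\le h_{n+2}\le Q^2h_n$. By \eqref{eq:bdd}, on each compact set these two bounds differ
from $-\bar h_{n+1}$ and $\bar h_n$, respectively, by at most a constant times $u_n$. This gives the
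last claim of 1).

2) Take $q:=e^{-c_0/(2\tau)}$, so that $\rho\le q^2$ by Corollary~\ref{cor:gap}. Let $m$ be the least
integer with $q^{m-2}\le1/4$. Then $4\rho^{m-1}\le q^m$ and $q^{2m+4}\ge q^{10}/16\ge1/32$. Hence
$\alpha\ge10^{-4}$. In Lemma~\ref{lem:entrance} we can therefore take
$k\le C\tau\ln(2+\delta_0+u_0)$, which gives $J\le n_0$. Now \eqref{eq:ind} yields
$\delta_n\le e^{-c_0(n-J)/\tau}$ for $n\ge J$. If $f_0=0$, then $\delta_0+u_0\le C\kappa$ by
Proposition~\ref{pr:L2}, and $\tau\le\kappa$.
\end{proof}

\section{Exemplary marginals}\label{S:examples}
The first example illustrates the scope of (A.1). The other two show in what sense the results
are sharp. Here we use the original coordinates.

\begin{example}
Assumption (A.1) holds for logistic and Gumbel laws, gamma laws with shape at least one, uniform
laws on convex bodies, and densities proportional to $e^{-\|x\|}$ for any norm. It is preserved by
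products and convolutions. Any two such laws on the same space may be paired.

For instance, let $\mu$ and $\nu$ have densities proportional to $e^{-b_1|x|}$ and $e^{-b_2|y|}$ on
$\bR$. Then $\int e^{\lambda c}\,d(\mu\otimes\nu)=\infty$ for every $\lambda>0$. Nevertheless,
Theorem~\ref{th:main} applies with $\tau=1+2/(\varepsilon b_1b_2)$.
\end{example}

\begin{example}
Let $\mu$ and $\nu$ be centred Gaussian laws on $\bR$. Then $\pi$ is Gaussian, and its correlation
$r\in(0,1)$ is determined by the coefficient of $xy$ in its log-density:
\[
\frac{r}{(1-r^2)\,\sigma_\mu\sigma_\nu}=\frac1\varepsilon .
\]
For a Gaussian pair the maximal correlation is $\rho=r$. Therefore
$1-\rho\le\min\{1,\varepsilon/(2\sigma_\mu\sigma_\nu)\}\le2/\tau$, and Corollary~\ref{cor:gap} is sharp
up to the value of $c_0$.

If $h_0(y)=y$, then all $h_n$ are affine, with $v_{n+1}=rv_n$ and $\delta_n=\frac12(1-r^2)v_n^2$. So
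$\rho$ cannot be replaced by a smaller number in Theorem~\ref{th:main}. For a related lower bound
see \cite{CDV}.

Taking the $d$-fold product of this example leaves $\rho$ unchanged, while $\tau$ grows linearly
in $d$. We do not know whether, under (A.1), the traces in the definition of $\tau$ can be replaced
by operator norms.
\end{example}

\begin{example}
Let $0<p<1$ and $\varepsilon=1$, and let $\mu=\nu$ have density proportional to $e^{-|x|^p}$ on $\bR$.
We show that $\rho=1$. Thus Corollary~\ref{cor:gap} fails in this family as soon as the tails are
heavier than exponential. In this example $C$ may depend on $p$.

By symmetry and uniqueness, $\pi(dx,dy)=e^{-(x-y)^2/2}\lambda(dx)\lambda(dy)$ for some measure
$\lambda$. Let $B_i:=[i,i+1)$ and $m_i:=\mu(B_i)$. We have
$e^{-1/2}\lambda(B_i)^2\le\pi(B_i\times B_i)\le m_i$, and so, for $i>j$,
\[
\pi(B_i\times B_j)\le e^{1/2}\sqrt{m_im_j}\;e^{-(i-j-1)^2/2}.
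\]
Since $\big||x|^p-|y|^p\big|\le1+|x-y|$, we have $m_i\le Ce^{|i-R|}m_R$ for all integers $i,R$.
Consequently,
\[
\pi(x\ge R>y)\le Cm_R\sum_{i\ge R>j}e^{(i-j)/2-(i-j-1)^2/2}\le Cm_R .
\]
For $f=\mathbf 1_{[R,\infty)}$, the correlation of $f(x)$ and $f(y)$ under $\pi$ equals
$1-\pi(x\ge R>y)/\Var_\mu(f)$. As $p<1$, we have $m_R/\mu([R,\infty))\to0$ when $R\to\infty$. Hence
this correlation tends to one.
\end{example}

{\small
\begin{thebibliography}{99}
\bibitem{AidStr} S. Aida and D. Stroock, \emph{Moment estimates derived from Poincar\'e and
logarithmic Sobolev inequalities}, Math. Res. Lett. 1 (1994), 75--86.
\bibitem{ADM} O. D. Akyildiz, P. Del Moral and J. Miguez, \emph{On the contraction properties of
Sinkhorn semigroups}, arXi\!v:2503.09887.
\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and geometry of Markov diffusion
operators}, Springer, 2014.
\bibitem{Bor} C. Borell, \emph{Convex measures on locally convex spaces}, Ark. Mat. 12 (1974),
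239--252.
\bibitem{BraLie} H. J. Brascamp and E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and
Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an
application to the diffusion equation}, J. Funct. Anal. 22 (1976), 366--389.
\bibitem{CheGeoPav} Y. Chen, T. Georgiou and M. Pavon, \emph{Entropic and displacement
interpolation: a computational approach using the Hilbert metric}, SIAM J. Appl. Math. 76 (2016),
2375--2396.
\bibitem{ChePoo} S. Chewi and A.-A. Pooladian, \emph{An entropic generalization of Caffarelli's
contraction theorem via covariance inequalities}, C. R. Math. 361 (2023), 1471--1482.
\bibitem{CCGT} A. Chiarini, G. Conforti, G. Greco and L. Tamanini, \emph{A semiconcavity approach
to stability of entropic plans and exponential convergence of Sinkhorn's algorithm},
arXiv:2412.09235.
\bibitem{CDV} L. Chizat, A. Delalande and T. Va\v{s}kevi\v{c}ius, \emph{Sharper exponential
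convergence rates for Sinkhorn's algorithm in continuous settings}, arXiv:2407.01202.
\bibitem{CDG} G. Conforti, A. Durmus and G. Greco, \emph{Quantitative contraction rates for
Sinkhorn's algorithm: beyond bounded costs and compact marginals}, arXiv:2304.04451.
\bibitem{Cut} M. Cuturi, \emph{Sinkhorn distances: lightspeed computation of optimal transport},
Advances in Neural Information Processing Systems 26, 2013.
\bibitem{DelJas} P. Del Moral and A. Jasra, \emph{New trends in the stability of Sinkhorn
semigroups}, arXiv:2601.12633.
\bibitem{DGK} P. Dvurechensky, A. Gasnikov and A. Kroshnin, \emph{Computational optimal transport:
complexity by accelerated gradient descent is better than by Sinkhorn's algorithm}, Proceedings of
ICML, 2018.
\bibitem{Eck} S. Eckstein, \emph{Hilbert's projective metric for functions of bounded growth and
exponential convergence of Sinkhorn's algorithm}, arXiv:2311.04041.
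\bibitem{EckNut} S. Eckstein and M. Nutz, \emph{Quantitative stability of regularized optimal
transport and convergence of Sinkhorn's algorithm}, arXiv:2110.06798.
\bibitem{FraLor} J. Franklin and J. Lorenz, \emph{On the scaling of multidimensional matrices},
Linear Algebra Appl. 114/115 (1989), 717--735.
\bibitem{GhoNut} P. Ghosal and M. Nutz, \emph{On the convergence rate of Sinkhorn's algorithm},
arXiv:2212.06000.
\bibitem{HaiMat} M. Hairer and J. C. Mattingly, \emph{Yet another look at Harris' ergodic theorem
for Markov chains}, Seminar on Stochastic Analysis, Random Fields and Applications VI,
Birkh\"auser, 2011, 109--117.
\bibitem{Kol} A. V. Kolesnikov, \emph{Hessian metrics, $CD(K,N)$-spaces, and optimal transportation
of log-concave measures}, Discrete Contin. Dyn. Syst. 34 (2014), 1511--1532.
\bibitem{Leg} F. L\'eger, \emph{A gradient descent perspective on Sinkhorn}, Appl. Math. Optim. 84
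(2021), 1843--1855.
\bibitem{Mil} E. Milman, \emph{On the role of convexity in isoperimetry, spectral gap and
concentration}, Invent. Math. 177 (2009), 1--43.
\bibitem{Nut} M. Nutz, \emph{Introduction to entropic optimal transport}, lecture notes, Columbia
University, 2021.
\bibitem{NutWie} M. Nutz and J. Wiesel, \emph{Stability of Schr\"odinger potentials and convergence
of Sinkhorn's algorithm}, arXiv:2201.10059.
\bibitem{PitSte} M. Pitera and \L. Stettner, \emph{Long run risk sensitive portfolio with general
factors}, Math. Methods Oper. Res. 83 (2016), 265--293.
\bibitem{Pre} A. Pr\'ekopa, \emph{On logarithmic concave measures and functions}, Acta Sci. Math.
(Szeged) 34 (1973), 335--343.
\bibitem{RobRos} G. O. Roberts and J. S. Rosenthal, \emph{Geometric ergodicity and hybrid Markov
chains}, Electron. Commun. Probab. 2 (1997), 13--25.
\end{thebibliography}
}

\end{document}
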